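\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\calP}{\mathcal P}
\newcommand{\calF}{\mathcal F}
\newcommand{\calX}{\mathcal X}
\newcommand{\calT}{\mathcal T}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ZeroExt}[1]{\ensuremath{\mbox{\tt 0-Ext}[#1]}}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1}\quad}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\supp}{supp}

\title{\Large\bf Minimum $0$-extension and all tractable finite-valued CSPs\\ in subquadratic time}
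\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thapper and \v{Z}ivn\'y proved that a finite-valued constraint language is either NP-hard or is solved by a linear programming relaxation. The tractable side contains the minimum $0$-extension problem on orientable modular graphs, its generalization by Dvorak and Kolmogorov, and sums of submodular functions on any finite lattice. General-purpose methods for solving the relaxation have running time bounds that are at least quadratic in the number $m$ of terms.

We prove that every language on the tractable side can be solved exactly by a deterministic algorithm in $O(m^{2-\delta})$ arithmetic operations, where $\delta>0$ depends only on the language. If the terms carry integer weights with sum $M$, the bound is $O(mM^{1-\delta})$.

The algorithm rests on a new structure theorem. For a finite set with a commutative idempotent operation, the space of real functions is a direct sum indexed by the congruences, compatibly with all quotients. As a result, the marginalization constraints on invariant relations are described by a graph Laplacian, which we use as a preconditioner. We also show how to round a solution of the relaxation in nearly linear time.
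\end{abstract}

\section{Introduction}

Fix a finite set $D$ and a finite set $\Phi$ of functions of the form $f:D^{r_f}\to\mathbb Q$, called a \emph{finite-valued language}. We are interested in the problem
\begin{equation}\label{eq:vcsp}
\min_{z\in D^n} f_{\mathcal I}(z),\qquad f_{\mathcal I}(z)=\sum_{t\in T}c_t\,f_t(z_{v(t,1)},\ldots,z_{v(t,r_t)}),
\end{equation}
where $f_t\in\Phi$ and the weights $c_t$ are positive integers. This is the \emph{Valued Constraint Satisfaction Problem} (VCSP) for $\Phi$. We write $m=|T|$ and $M=\sum_tc_t$, so $M=m$ for unweighted instances.

A motivating example is the \emph{minimum $0$-extension problem} $\ZeroExt{\mu}$ for a rational metric $\mu$ on $D$. Its language consists of $\mu$ and the functions $\mu(\cdot,a)$, $a\in D$. Dvorak and Kolmogorov~\cite{DK} introduced the problem $\ZeroExt{\mu,F}$, which also allows the distances $\mu(\cdot,U)$ to the pairs $U$ in a fixed family $F\subseteq\binom D2$.

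\subsection{Complexity classifications and running times}

Karzanov~\cite{Karzanov} and Hirai~\cite{Hirai} showed that $\ZeroExt{\mu}$ is tractable when the graph $H_\mu$ of the metric is orientable modular, and NP-hard in all other cases. For $\ZeroExt{\mu,F}$ the criterion is that $H_\mu$ be \emph{$F$-orientable modular}~\cite{DK}. The general classification is as follows; fractional polymorphisms are defined in Section~\ref{sec:background}.

\begin{theorem}[\cite{TZ,KTZ}]\label{th:TZ}
For every finite-valued language there is a set $D'\subseteq D$ such that restricting the labels to $D'$ changes the optimum of no instance, and one of the following holds.
\begin{itemize}
\item[\rm(a)] The restricted language admits a binary idempotent symmetric fractional polymorphism. The Basic LP relaxation (BLP) is tight for every language with this property.
\item[\rm(b)] The language is NP-hard.
\end{itemize}
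\end{theorem}

Much less is known about how fast the problems in case (a) can be solved. Some of them reduce to maximum flow and so take almost linear time~\cite{Chen}. Examples are $0$-extension on median graphs~\cite{Chepoi} and sums of submodular set functions of bounded arity~\cite{Axiotis}. For arbitrary orientable modular graphs, Hirai's algorithm and its faster version in~\cite{DK} solve a linear program of size $\Theta(m)$ at each step.

For unrestricted languages, BLP is as hard as general linear programming~\cite{PW}. General LP solvers take about matrix multiplication time~\cite{CLS}, and first-order methods~\cite{Nesterov} find the optimal value in $O(mM)$ operations. We are not aware of an earlier subquadratic bound for case (a), or even for $0$-extension on all orientable modular graphs.

\myparagraph{Our results}
Throughout, time means the number of arithmetic operations on real numbers, and hidden constants depend only on the language.

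\begin{theorem}\label{th:main}
Suppose that $\Phi$ admits a binary idempotent symmetric fractional polymorphism. Then there is $\delta>0$ such that an optimal labeling of~\eqref{eq:vcsp} can be computed deterministically in time $O(mM^{1-\delta})$.
\end{theorem}

Any $\delta<1/(4k+9)$ will do, where $k$ is a parameter defined in Section~\ref{sec:background}. We always have $k\le|D|^r$, where $r$ is the largest arity in $\Phi$. Together with Theorem~\ref{th:TZ} this gives a sharper dichotomy.

\begin{corollary}\label{cor:dichotomy}
Every finite-valued language is NP-hard, or its unweighted instances can be solved in time $O(m^{2-\delta})$ for some $\delta>0$.
\end{corollary}

\begin{corollary}\label{cor:examples}
The bound $O(mM^{1-\delta})$ holds for
\begin{itemize}
\item[\rm(a)] $\ZeroExt{\mu,F}$ when $H_\mu$ is $F$-orientable modular, with $\delta=1/(4|D|^2+10)$;
\item[\rm(b)] every finite language of submodular functions of arity at most $r$ on a lattice of height $h$, with $\delta=1/(4rh+14)$.
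\end{itemize}
\end{corollary}

The exponent $\delta$ is small, and the bound is polynomial in the weights and not in their logarithms. We return to both points in Section~\ref{sec:open}.

\subsection{A structure shared by all tractable languages}

Dvorak and Kolmogorov name the search for the structure of tractable finite-valued languages as a motivation of their work, and ask whether it is $L$-convexity on extended modular complexes. We do not settle that question. We identify a different structure that all these languages share and that is enough for a faster algorithm.

Let $R\subseteq D^r$ be closed under a commutative idempotent binary operation. We show that every linear equation satisfied by the marginals of all distributions on $R$ follows from equations that involve two coordinates. Moreover, these equations can be written in coordinates that agree across all such relations. A system of marginalization constraints then says that certain vertices of an auxiliary graph have equal potentials. For semilattices this can be read off from the M\"obius basis (see~\cite{Solomon}). Our proof does not use associativity.

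\subsection{Summary of contributions}

Theorem~\ref{th:main} has three ingredients. The first is the decomposition theorem behind the statement above (Theorem~\ref{th:decomposition}).

The second is a way to use it. From a rough solution of BLP we build a weighted cover of the instance, in which every term carries an invariant relation. Any optimal labeling lies inside almost all of these relations. We then run accelerated gradient descent in the norm of the resulting Laplacian. Graph covers are a known way to view BLP~\cite{Vontobel}, and accelerated descent was combined with Laplacian solvers for maximum flow in~\cite{LRS}.

The third is a nearly linear rounding procedure (Theorem~\ref{th:rounding}). It replaces the usual method of fixing variables one by one, which needs a new LP for each variable. It is based on the correlation decay phenomenon discovered by Brown-Cohen and Raghavendra~\cite{BCR}, and the use of the Berry--Esseen theorem in its proof is their idea.

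Section~\ref{sec:background} collects definitions and known tools. Section~\ref{sec:algorithm} states the intermediate results, gives the algorithm and deduces Theorem~\ref{th:main}. The intermediate results are proved in Sections~\ref{sec:proofs} and~\ref{sec:rounding}, and Section~\ref{sec:open} lists open questions.

\section{Background}\label{sec:background}

\myparagraph{Fractional polymorphisms}
A \emph{binary idempotent symmetric fractional polymorphism} of $\Phi$ is a probability distribution $\omega$ on operations $g:D^2\to D$ with $g(a,a)=a$ and $g(a,b)=g(b,a)$, such that
\begin{equation}\label{eq:fpol}
\EE_{g\sim\omega}\,f(g(s,s'))\le\tfrac12\big(f(s)+f(s')\big)\qquad\forall f\in\Phi,\ s,s'\in D^{r_f}.
\end{equation}
Operations act on tuples componentwise. We fix such an $\omega$ and one operation $\circ\in\supp(\omega)$.

Inequality~\eqref{eq:fpol} survives scaling, identifying arguments and adding dummy arguments. We may therefore assume that all functions are integer-valued, that each term has exactly $r$ distinct variables, and that each variable occurs in some term. For a labeling $z$ we write $z_t=(z_{v(t,1)},\ldots,z_{v(t,r)})$.

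\myparagraph{Algebras}
An \emph{algebra} will mean a finite nonempty set $A$ with a commutative idempotent binary operation $\circ$. A \emph{congruence} is an equivalence relation on $A$ that is preserved by $\circ$. The congruences form a lattice $\Con(A)$ under inclusion. Its join is the join of equivalence relations, and its top element $\top$ has a single class.

For $S\subseteq D^r$ or $S\subseteq D$ let $\langle S\rangle$ be the subalgebra generated by $S$. Let $k$ be the least integer such that, for all $S\subseteq D^r$, every element of $\langle S\rangle$ is generated by at most $k$ elements of $S$. Clearly $k\le|D|^r$.

\myparagraph{The BLP relaxation}
Let $\pi_j:D^r\to D$ be the $j$-th projection. We apply maps to signed measures by taking the image measure, so $\pi_jx\in\RR^D$ is the $j$-th marginal of $x\in\RR^{D^r}$. The negative part of $x$ is $x^-=\max(-x,0)$, and $\|\cdot\|$ is the Euclidean norm.

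Let $\calP$ be the set of families $\lambda=(\lambda_t)_{t\in T}$ of distributions on $D^r$ for which $\pi_j\lambda_t$ depends only on the variable $v(t,j)$. BLP minimizes $\cost(\lambda)=\sum_tc_t\langle f_t,\lambda_t\rangle$ over $\calP$. By Theorem~\ref{th:TZ}(a), its value equals $\OPT=\min_zf_{\mathcal I}(z)$. We call $\ex(\lambda)=\cost(\lambda)-\OPT\ge0$ the \emph{excess} of $\lambda\in\calP$.

A \emph{signed solution} is a pair $(x,\nu)$, where each $x_t\in\RR^{D^r}$ has entries summing to $1$ and $\nu_i\in\RR^D$ is arbitrary. Its cost $\cost(x)$ is given by the same formula, and its \emph{error} is
\[
\err(x,\nu)=\sum_tc_t\Big(\|x_t^-\|_1+\sum_j\|\pi_jx_t-\nu_{v(t,j)}\|_1\Big).
\]

\begin{lemma}\label{lemma:repair}
{\rm(a)} Given a signed solution, one can find in time $O(m)$ a point $\lambda\in\calP$ with $\sum_tc_t\|\lambda_t-x_t\|_1=O(\err(x,\nu))$.

{\rm(b)} There are vectors $y_{tj}\in\RR^D$ and nonnegative vectors $\rho_t\in\RR^{D^r}$, all with entries of size $O(1)$, such that every signed solution satisfies
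\begin{equation}\label{eq:dual}
\cost(x)=\OPT+\sum_tc_t\langle\rho_t,x_t\rangle+\sum_{t,j}c_t\langle y_{tj},\pi_jx_t-\nu_{v(t,j)}\rangle .
\end{equation}
\end{lemma}
\begin{proof}
(a) Delete the negative entries of $x_t$ and normalize. This moves $x_t$ by at most $2\|x_t^-\|_1$. Replace each $\nu_i$ by the nearest marginal $\pi_jx_t$ with $v(t,j)=i$, which at most doubles the error. Finally, draw a tuple from $x_t$ and change its $j$-th coordinate according to an optimal coupling of $\pi_jx_t$ and $\nu_{v(t,j)}$, for each $j$. Let $\lambda_t$ be the law of the result.

(b) By (a), for a large constant $C$ the minimum of $\cost(x)+C\err(x,\nu)$ over distributions $x_t$ and arbitrary $\nu$ equals $\OPT$. By LP duality there are $y_{tj}\in[-C,C]^D$ for which the minimum of $\cost(x)-\sum_{t,j}c_t\langle y_{tj},\pi_jx_t-\nu_{v(t,j)}\rangle$ over the same set equals $\OPT$. As this minimum is finite, the coefficient of $\nu$ vanishes. Let $\rho_t$ be the function $s\mapsto f_t(s)-\sum_jy_{tj}(s_j)$ minus its minimum.
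\end{proof}

\myparagraph{Numerical tools}
We use the following two results. The first is a deterministic version of the solver of Spielman and Teng~\cite{ST}.

\begin{theorem}[{\cite[Corollary 6.9]{Chuzhoy}}]\label{th:laplace}
Let $\mathbf L$ be the Laplacian of a graph with $m$ edges and weights in $[1/W,W]$. Given $b$ and $\zeta\in(0,1/2)$, one can compute $\mathbf L^\dagger b$ with relative error $\zeta$ in the norm defined by $\mathbf L$, deterministically and in time $m^{1+o(1)}\log^{O(1)}(W/\zeta)$.
\end{theorem}

By adding a ground vertex, the same holds for a Laplacian plus a positive diagonal matrix. A function is called \emph{$L$-smooth} if its gradient is $L$-Lipschitz.

\begin{theorem}[{\cite[Proposition 2]{SLB}}]\label{th:agd}
Let $Q$ be a convex $L$-smooth function on a Euclidean space with a minimizer $x^*$. Run the accelerated gradient method from the origin, and suppose that each gradient is computed with an error of norm at most $e$. Then the $K$-th iterate satisfies
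\[
Q(x^{(K)})-Q(x^*)\le\frac{2L}{(K+1)^2}\Big(\|x^*\|+\frac{K(K+1)e}{L}\Big)^2 .
\]
\end{theorem}

\section{Congruence coordinates and the algorithm}\label{sec:algorithm}

Let $A$ be an algebra. For $\theta\in\Con(A)$ let $U_\theta\subseteq\RR^A$ be the space of functions that are constant on the classes of $\theta$. We identify it with $\RR^{A/\theta}$ and give it the standard inner product of $\RR^{A/\theta}$. Let $V_\theta$ be the orthogonal complement of $\sum_{\eta>\theta}U_\eta$ in $U_\theta$. It consists of the functions on $A/\theta$ that are orthogonal to everything coming from a smaller quotient.

\begin{theorem}\label{th:decomposition}
For every algebra $A$ we have $\RR^A=\bigoplus_{\theta\in\Con(A)}V_\theta$.
\end{theorem}

The content of the theorem is that the sum is direct. Some assumption on $\circ$ is needed. If $A$ has three elements and every equivalence relation is a congruence, then the dimensions of the spaces $V_\theta$ add up to four.

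For a signed measure $x\in\RR^A$ let $x^\theta\in V_\theta$ be the orthogonal projection onto $V_\theta$ of the image of $x$ in $\RR^{A/\theta}$. We call these vectors the \emph{congruence coordinates} of $x$. Note that $x^\top$ is the total mass of $x$.

\begin{corollary}\label{cor:coordinates}
{\rm(a)} The map $x\mapsto(x^\theta)_\theta$ is a linear bijection from $\RR^A$ to $\prod_\theta V_\theta$.

{\rm(b)} Let $\pi:A\to B$ be a surjective homomorphism and $\theta\in\Con(B)$. The isomorphism $A/\pi^{-1}\theta\cong B/\theta$ identifies $V_{\pi^{-1}\theta}$ with $V_\theta$, and $(\pi x)^\theta=x^{\pi^{-1}\theta}$.
\end{corollary}
\begin{proof}
If all $x^\theta$ vanish then $x$ annihilates each $V_\theta$, so $x=0$. The dimensions agree by Theorem~\ref{th:decomposition}, which gives (a). Part (b) holds because $V_\theta$ depends only on the algebra $B/\theta$.
\end{proof}

Thus the congruence coordinates of a measure can be chosen freely, and taking a marginal means copying some of them.

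\myparagraph{Finding the algebras}
Let $N$ be an integer parameter with $k\le N\le M$. We begin with a rough solution of BLP that gives some mass to almost all tuples of any optimal labeling.

\begin{lemma}\label{lemma:spread}
In time $O(mN^{2k+4})$ one can find $\lambda\in\calP$ such that $\ex(\lambda)=O(M/N^{k+1})$ and every optimal labeling $z$ satisfies $\sum_tc_te^{-N\lambda_t(z_t)}=O(M/N)$.
\end{lemma}

Fix this $\lambda$ and an optimal labeling $z$. Let $R_t\subseteq D^r$ be the random subalgebra generated by $N$ independent samples from $\lambda_t$, and put $p_t(R)=\Pr[R_t=R]$. For a variable $i$ and a subalgebra $A\subseteq D$, define $p_i(A)$ in the same way from the marginal of $\lambda$ at $i$. No actual sampling is needed. We have $\Pr[R_t\subseteq R]=\lambda_t(R)^N$ for every subalgebra $R$, so M\"obius inversion gives all these numbers in time $O(m\log(2N))$.

\begin{lemma}\label{lemma:sampling}
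\leavevmode
\begin{itemize}
\item[\rm(a)] $\sum_{R:\,\pi_jR=A}p_t(R)=p_{v(t,j)}(A)$ for all $t,j,A$.
\item[\rm(b)] $\sum_tc_t\Pr[z_t\notin R_t]=O(M/N)$.
\item[\rm(c)] In time $O(m)$ one can find $\tilde\lambda\in\calP$ and $\Lambda>0$ such that $\Lambda\ex(\tilde\lambda)=O(M/N)$ and $\Pr[s\in R_t]\le\Lambda\tilde\lambda_t(s)$ for all $t,s$.
\end{itemize}
\end{lemma}

\myparagraph{The cover}
Form a directed graph with a \emph{term node} $(t,R)$ whenever $p_t(R)>0$ and a \emph{variable node} $(i,A)$ whenever $p_i(A)>0$. For each $j\in[r]$ there is an arc $e$ from $(t,R)$ to $(v(t,j),\pi_jR)$, and we write $\pi_e=\pi_j$. The node $(t,R)$ and its arcs get two weights,
\[
w=c_tp_t(R),\qquad\hat w=w+1/N .
\]
The weights $w,\hat w$ of a variable node are the sums of the corresponding weights of its arcs. There are $O(m)$ nodes and arcs, and their total weight is $O(M)$.

A node $u$ has a set of labels $X_u$, which is $D^r$ or $D$, and a subalgebra $A_u\subseteq X_u$, which is $R$ or $A$. Let $\calX$ be the affine space of families $x=(x_u)$ in which each $x_u\in\RR^{X_u}$ has total mass $1$. Write $x_u=x_u^\ins+x_u^\out$ for the parts of $x_u$ inside and outside $A_u$. By Corollary~\ref{cor:coordinates}(a), the vectors
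\[
x_u^\out\qquad\mbox{and}\qquad x_u^\theta:=(x_u^\ins)^\theta\quad(\theta\in\Con(A_u),\ \theta\ne\top)
\]
are free affine coordinates on $\calX$. We use them to regard $\calX$ as a vector space, and give it the Euclidean norm
\begin{equation}\label{eq:norm}
\|x\|_\calX^2=\sum_u\hat w_u\Big(\|x_u^\out\|^2+\frac1N\sum_{\theta\ne\top}\|x_u^\theta\|^2\Big)+\sum_{e=(u,u')}\hat w_e\sum_{\top\ne\theta\in\Con(A_{u'})}\big\|x_u^{\pi_e^{-1}\theta}-x_{u'}^\theta\big\|^2 .
\end{equation}
On $\calX$ we define a cost and a penalty for infeasibility:
\begin{align*}
\cost(x)&=\sum_{u=(t,R)}w_u\langle f_t,x_u\rangle,\\
\pen(x)&=\sum_{e=(u,u')}w_e\|\pi_ex_u-x_{u'}\|^2+\sum_{u=(t,R)}w_u\Big(\|(x_u^\out)^-\|^2+\frac1N\|(x_u^\ins)^-\|^2\Big).
\end{align*}
Let $x^z\in\calX$ put unit mass on $z_t$ at each node $(t,R)$ and on $z_i$ at each node $(i,A)$. It has cost $\OPT$ and penalty $0$.

\begin{lemma}\label{lemma:norm}
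\leavevmode
\begin{itemize}
\item[\rm(a)] The function $\pen$ is convex and $O(1)$-smooth with respect to $\|\cdot\|_\calX$.
\item[\rm(b)] $\|x^z\|_\calX^2=O(M/N)$.
\item[\rm(c)] $\cost(x)\ge\OPT-O\big(\sqrt{M\pen(x)}\big)$ for all $x\in\calX$.
\item[\rm(d)] The gradient of a given linear function with respect to $\|\cdot\|_\calX$ can be computed with relative error $\zeta$ in time $m^{1+o(1)}\log^{O(1)}(M/\zeta)$.
\end{itemize}
\end{lemma}

The number of steps of a first-order method is governed by the product of two quantities: the distance to an optimal solution and the size of the dual multipliers. In the usual norm both have order $\sqrt M$. Part (b) reduces the first one to $\sqrt{M/N}$. Part (c) says that the second one has not grown, although negative entries inside the algebras are penalized $N$ times less. This leads to the following bound.

\begin{theorem}\label{th:solve}
For every constant $\varepsilon>0$, given $\lambda$, one can find a point of $\calP$ with excess at most $\varepsilon$ in time $(M/\sqrt N)\,m^{1+o(1)}\log^{O(1)}M$.
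\end{theorem}

The last ingredient turns such a point into a labeling.

\begin{theorem}\label{th:rounding}
Given any $\lambda'\in\calP$ and $\varepsilon\in(0,1/2]$, one can find in time $O(m\log^2(M/\varepsilon))$ a labeling $z'$ with $f_{\mathcal I}(z')\le\cost(\lambda')+\varepsilon$.
\end{theorem}

\myparagraph{The algorithm}
If $M$ is below a suitable constant we use exhaustive search. Otherwise we set $N=\lceil M^{2/(4k+9)}\rceil$, so that $k\le N\le M$, and proceed as follows.
\begin{enumerate}
\item Compute $\lambda$ by Lemma~\ref{lemma:spread} and build the cover.
\item Compute $\lambda'\in\calP$ with $\ex(\lambda')\le1/3$ by Theorem~\ref{th:solve}.
\item Round $\lambda'$ by Theorem~\ref{th:rounding} with $\varepsilon=1/3$.
\end{enumerate}
The output has an integer cost that is at most $\OPT+2/3$, so it is optimal. Both $N^{2k+4}$ and $M/\sqrt N$ are $O(M^{1-1/(4k+9)})$. Since $m\le M$, the total time is $O(mM^{1-\delta})$ for every $\delta<1/(4k+9)$. This proves Theorem~\ref{th:main}.

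For Corollary~\ref{cor:examples}(a), it is shown in~\cite[Sections 3 and 6.1]{DK} that the language of $\ZeroExt{\mu,F}$ admits a binary symmetric fractional polymorphism. Applying~\eqref{eq:fpol} to $\mu(\cdot,a)$ with $s=s'=a$ shows that it is idempotent, and $k\le|D|^2$. For part (b), let $\omega$ be uniform on $\{\wedge,\vee\}$ and let $\circ$ be $\wedge$. The partial meets of an irredundant meet form a chain in $D^r$, so $k\le rh+1$.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:decomposition}: the decomposition}

Downward induction on $\theta$ gives $U_\theta=\sum_{\eta\ge\theta}V_\eta$. In particular the spaces $V_\theta$ span $\RR^A$. We will also use the identity $U_\theta\cap U_\eta=U_{\theta\vee\eta}$.

Suppose that the sum is not direct. Choose an inclusion-minimal upward closed set $\calF\subseteq\Con(A)$ for which $\sum_{\theta\in\calF}V_\theta$ is not direct. Let $E=\bigoplus_{\theta\in\calF}V_\theta$ be the external direct sum, let $\sigma:E\to\RR^A$ be the summation map, and let $K=\ker\sigma\ne0$.

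Let $\theta_1,\ldots,\theta_\ell$ be the minimal elements of $\calF$, and let $P_i:E\to V_{\theta_i}$ be the coordinate projection. The set $\calF\setminus\{\theta_i\}$ is upward closed, so the minimality of $\calF$ implies that
\begin{equation}\label{eq:injective}
\mbox{each $P_i$ is injective on $K$.}
\end{equation}
If $\ell=1$ then $P_1K\subseteq V_{\theta_1}\cap\sum_{\eta>\theta_1}U_\eta=0$, which is impossible. Hence $\ell\ge2$.

It follows that for $\theta\in\calF$ the upward closed set $\{\eta:\eta\ge\theta\}$ is a proper subset of $\calF$. Therefore $\sigma$ maps $E_\theta=\bigoplus_{\eta\ge\theta}V_\eta$ bijectively onto $U_\theta$. The inverses for $\theta$ and for $\eta$ agree on $U_{\theta\vee\eta}=U_\theta\cap U_\eta$. Together they give a map
\[
\iota:\bigcup_{\theta\in\calF}U_\theta\to E
\]
that is linear on each $U_\theta$, $\theta\in\calF$. Note that $P_i$ vanishes on $E_{\theta_j}$ for $j\ne i$.

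A \emph{dependency} is a tuple $u=(u_1,\ldots,u_\ell)$ with $u_i\in U_{\theta_i}$ and $\sum_iu_i=0$. It defines an element $[u]=\sum_i\iota(u_i)$ of $K$. Every element of $K$ has this form, because $E=\sum_iE_{\theta_i}$. If a map $h:A\to A$ preserves all $\theta_i$, then composing each $u_i$ with $h$ gives a new dependency $u^h$.

Put $\tau=\theta_1\vee\ldots\vee\theta_\ell$. Let $b:A\to A$ send each element to a fixed representative of its $\tau$-class, and define
\[
h_y(x)=x\circ y,\qquad s(x)=x\circ b(x).
\]
The maps $b$, $h_y$ and $s$ preserve all $\theta_i$.

\begin{lemma}\label{lemma:translate}
For every dependency $u$, the element $[u^{h_y}]$ depends only on the $\tau$-class of $y$.
\end{lemma}
\begin{proof}
If $y$ and $y'$ are $\theta_i$-related, then $u^{h_y}$ and $u^{h_{y'}}$ have the same $i$-th entry. Hence $P_i[u^{h_y}]=P_i[u^{h_{y'}}]$, and the two elements are equal by~\eqref{eq:injective}. The relations $\theta_i$ generate $\tau$.
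\end{proof}

\begin{lemma}\label{lemma:half}
Every dependency $u$ satisfies $[u]=2[u^s]$.
\end{lemma}
\begin{proof}
Define
\[
F_i(x,y)=u_i(x\circ y)-u_i(x\circ b(y))-u_i(b(x)\circ y)+u_i(b(x)\circ b(y)).
\]
This is an element of $U_{\theta_i}\otimes U_{\theta_i}$, and it is symmetric because $\circ$ is commutative. Consider the symmetric tensor
\[
W=\sum_i(\iota\otimes\iota)F_i\in E\otimes E .
\]

We first show that $W=0$. View $(\mathrm{id}\otimes\sigma)W\in E\otimes\RR^A$ as the function $y\mapsto\sum_i\iota(F_i(\cdot,y))$. For fixed $y$, the first two terms of $F_i$ contribute $[u^{h_y}]-[u^{h_{b(y)}}]$, which is $0$ by Lemma~\ref{lemma:translate}. The last two terms lie in $U_\tau$ as functions of $x$, and their sum over $i$ is $0$. They contribute $0$ since $\iota$ is linear on $U_\tau$. Thus $W\in E\otimes K$, and by symmetry $W\in(E\otimes K)\cap(K\otimes E)=K\otimes K$.

The map $P_1\otimes P_2$ vanishes on each $E_{\theta_i}\otimes E_{\theta_i}$, because $i\ne1$ or $i\ne2$. So it sends $W$ to $0$. By~\eqref{eq:injective} it is injective on $K\otimes K$. Hence $W=0$.

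Now we restrict to the diagonal. Define a linear map $\Delta:E\otimes E\to E$ on $v\otimes v'\in V_\alpha\otimes V_\beta$ as follows. If $\alpha\wedge\beta\in\calF$, put $\Delta(v\otimes v')=\iota(vv')$, where $vv'\in U_{\alpha\wedge\beta}$ is the pointwise product. Otherwise put $\Delta(v\otimes v')=0$. The first case applies whenever $\alpha,\beta\ge\theta_i$. Therefore $\Delta(\iota\otimes\iota)F_i$ is the image under $\iota$ of the function $x\mapsto F_i(x,x)$. By idempotency and commutativity,
\[
F_i(x,x)=u_i(x)-2u_i(s(x))+u_i(b(x)).
\]
We obtain $0=\Delta W=[u]-2[u^s]+[u^b]$. The entries of $u^b$ lie in $U_\tau$ and sum to $0$, so $[u^b]=0$.
\end{proof}

Applying Lemma~\ref{lemma:half} repeatedly, we get $[u^{s^a}]=2^{-a}[u]$ for all $a\ge0$. The map $s$ has only finitely many distinct powers, so $[u]=0$. This holds for every dependency, which contradicts $K\ne0$. \qed

\subsection{Proof of Lemma~\ref{lemma:spread}: the rough solution}

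Put $\gamma=N^{-k-1}$. For a family $x$ of distributions $x_t$ on $D^r$ define
\[
G(x)=\cost(x)+\gamma\sum_tc_t\sum_{s\in D^r}e^{-Nx_t(s)} .
\]
Let $\nu_i(x)$ be the average of the marginals $\pi_jx_t$ with $v(t,j)=i$, taken with weights $c_t$. Both $G$ and $\err(x,\nu(x))$ are convex and $O(1)$-Lipschitz in the norm $\sum_tc_t\|x_t\|_1$. In the Euclidean norm $(\sum_tc_t\|x_t\|^2)^{1/2}$ they are $O(\sqrt M)$-Lipschitz, and the domain has diameter $O(\sqrt M)$.

Take a large constant $C$. With $N^{2k+4}$ steps of the projected subgradient method, each taking time $O(m)$, we minimize $G(x)+C\err(x,\nu(x))$ up to an additive error $O(M/N^{k+2})$. Lemma~\ref{lemma:repair}(a) then gives $\lambda\in\calP$ with
\begin{equation}\label{eq:almostmin}
G(\lambda)\le\min_\calP G+O(\gamma M/N).
\end{equation}
Let $z$ be an optimal labeling and $\lambda^z\in\calP$ the corresponding integral point. Comparing $\lambda$ with $\lambda^z$ gives $\ex(\lambda)=O(\gamma M)$.

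Next compare $\lambda$ with $\lambda'=(1-\frac1N)\lambda+\frac1N\lambda^z$. We have $\cost(\lambda')\le\cost(\lambda)$. Fix $t,s$, put $a=\lambda_t(s)\in[0,1]$, and let $\chi=\lambda^z_t(s)\in\{0,1\}$. Since $e^a\le1+2a$ and $ae^{-Na}\le1/N$,
\[
e^{-N\lambda'_t(s)}=e^{-Na}e^{a}e^{-\chi}\le e^{-Na}e^{-\chi}+2/N .
\]
Summing, we get
\[
G(\lambda')\le G(\lambda)-(1-1/e)\,\gamma\sum_tc_te^{-N\lambda_t(z_t)}+O(\gamma M/N).
\]
Together with~\eqref{eq:almostmin} this gives the second claim. \qed

\subsection{Proof of Lemma~\ref{lemma:sampling}: the random subalgebras}

Part (a) follows from $\pi_j\langle S\rangle=\langle\pi_jS\rangle$. Part (b) follows from $\Pr[z_t\notin R_t]\le(1-\lambda_t(z_t))^N$ and Lemma~\ref{lemma:spread}.

For (c), let $\calT$ be the finite set of operations $D^k\to D$ that can be built from the $k$ projections using $\circ$. For any operation $\varphi:D^k\to D$ let $\varphi(\lambda)_t$ be the law of $\varphi(s^1,\ldots,s^k)$, where the $s^l$ are independent samples from $\lambda_t$. Since $\varphi$ acts componentwise, $\varphi(\lambda)\in\calP$.

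We claim that $\ex(\varphi(\lambda))=O(\ex(\lambda))$ for $\varphi\in\calT$. This is clear for projections. For two operations $\varphi,\psi$, inequality~\eqref{eq:fpol} gives
\[
\EE_{g\sim\omega}\ex\big(g(\varphi,\psi)(\lambda)\big)\le\tfrac12\big(\ex(\varphi(\lambda))+\ex(\psi(\lambda))\big).
\]
All excesses are nonnegative, so the one for $g=\circ$ is at most $1/\omega(\circ)$ times the right side. The claim follows by induction on a shortest expression for the operation.

Let $\tilde\lambda$ be the average of $\varphi(\lambda)$ over $\varphi\in\calT$, and let $\Lambda=|\calT|N^k$. Then $\Lambda\ex(\tilde\lambda)=O(M/N)$. Suppose that $s\in R_t$. By the definition of $k$, and since $N\ge k$, we have $s=\varphi(s^{l_1},\ldots,s^{l_k})$ for some $\varphi\in\calT$ and some distinct sample indices $l_1,\ldots,l_k$. The union bound gives $\Pr[s\in R_t]\le N^k\sum_{\varphi\in\calT}\varphi(\lambda)_t(s)=\Lambda\tilde\lambda_t(s)$. \qed

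\subsection{Proof of Lemma~\ref{lemma:norm}: properties of the cover}

Only finitely many algebras can occur as $A_u$. Hence $\|a\|^2$ and $\sum_\theta\|a^\theta\|^2$ are within constant factors of each other for $a\in\RR^{A_u}$, and passing from one set of coordinates to the other takes constant time.

\myparagraph{(a)}
The penalty is a weighted sum of squares of affine functions and squares of negative parts of affine functions. It is thus convex. For smoothness it suffices to show that every difference $d$ of two points of $\calX$ satisfies
\begin{equation}\label{eq:smooth}
\sum_{e=(u,u')}w_e\|\pi_ed_u-d_{u'}\|^2+\sum_{u=(t,R)}w_u\Big(\|d_u^\out\|^2+\frac1N\|d_u^\ins\|^2\Big)=O(\|d\|_\calX^2).
\end{equation}
Each $d_u$ has total mass $0$, so the $\top$-coordinate of $d_u^\ins$ is $O(\|d_u^\out\|)$. Therefore $\|d_u^\ins\|^2=O(\|d_u^\out\|^2+\sum_{\theta\ne\top}\|d_u^\theta\|^2)$, which handles the second sum.

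For an arc $e=(u,u')$, the map $\pi_e:A_u\to A_{u'}$ is a surjective homomorphism. By Corollary~\ref{cor:coordinates}(b), the measure $\pi_ed_u^\ins-d_{u'}^\ins$ has coordinates $d_u^{\pi_e^{-1}\theta}-d_{u'}^\theta$ for $\theta\ne\top$. Its $\top$-coordinate is $O(\|d_u^\out\|+\|d_{u'}^\out\|)$. Hence
\[
\|\pi_ed_u-d_{u'}\|^2=O\Big(\|d_u^\out\|^2+\|d_{u'}^\out\|^2+\sum_{\theta\ne\top}\big\|d_u^{\pi_e^{-1}\theta}-d_{u'}^\theta\big\|^2\Big).
\]
The arcs at any node $u$ have total weight at most $rw_u$, so~\eqref{eq:smooth} follows.

\myparagraph{(b)}
All coordinates of $x^z$ are $O(1)$. The terms of~\eqref{eq:norm} with the factor $1/N$ therefore contribute $O(M/N)$. Call a node $(t,R)$ and its arcs \emph{bad} if $z_t\notin R$. By Lemma~\ref{lemma:sampling}(b), their total $\hat w$-weight is $O(M/N+m/N)=O(M/N)$. An arc that is not bad contributes $0$ by Corollary~\ref{cor:coordinates}(b). A term node has mass outside $A_u$ only if it is bad, and a variable node only if all its arcs are bad. So the remaining terms also contribute $O(M/N)$.

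\myparagraph{(c)}
Average $x$ over the cover:
\begin{equation}\label{eq:average}
\bar x_t=\sum_Rp_t(R)\,x_{(t,R)},\qquad\bar\nu_i=\sum_Ap_i(A)\,x_{(i,A)} .
\end{equation}
Then $(\bar x,\bar\nu)$ is a signed solution with $\cost(\bar x)=\cost(x)$. For $i=v(t,j)$, Lemma~\ref{lemma:sampling}(a) gives $\pi_j\bar x_t-\bar\nu_i=\sum_Rp_t(R)(\pi_jx_{(t,R)}-x_{(i,\pi_jR)})$. By Cauchy--Schwarz,
\begin{equation}\label{eq:mismatch}
\sum_{t,j}c_t\|\pi_j\bar x_t-\bar\nu_{v(t,j)}\|_1+\sum_{u=(t,R)}w_u\|(x_u^\out)^-\|_1=O\big(\sqrt{M\pen(x)}\big).
\end{equation}
Substitute $(\bar x,\bar\nu)$ into~\eqref{eq:dual}. Using $\rho\ge0$ and~\eqref{eq:mismatch} we get
\[
\cost(x)\ge\OPT-O\big(\sqrt{M\pen(x)}\big)-\sum_{u=(t,R)}w_u\langle\rho_t,(x_u^\ins)^-\rangle .
\]
To bound the last sum we show that $\rho$ is small inside the algebras. Equation~\eqref{eq:dual} gives $\ex(\tilde\lambda)=\sum_tc_t\langle\rho_t,\tilde\lambda_t\rangle$. Since $0\le\rho_t(s)=O(1)$, Lemma~\ref{lemma:sampling}(c) yields
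\[
\sum_{u=(t,R)}w_u\sum_{s\in R}\rho_t(s)^2=\sum_{t,s}c_t\Pr[s\in R_t]\,\rho_t(s)^2=O(\Lambda\ex(\tilde\lambda))=O(M/N).
\]
Also $\sum_uw_u\|(x_u^\ins)^-\|^2\le N\pen(x)$, where $u$ ranges over term nodes. By Cauchy--Schwarz the last sum is $O(\sqrt{M\pen(x)})$.

\myparagraph{(d)}
We must solve a linear system with the matrix of the quadratic form~\eqref{eq:norm}. On the coordinates $x_u^\out$ this matrix is diagonal. For the other coordinates, build a graph whose vertices are the triples $(u,\theta,C)$, where $\top\ne\theta\in\Con(A_u)$ and $C\in A_u/\theta$. For each arc $e=(u,u')$ and each vertex $(u',\theta,C)$, add an edge of weight $\hat w_e$ between $(u',\theta,C)$ and $(u,\pi_e^{-1}\theta,\pi_e^{-1}C)$. Let $\mathbf S$ be the Laplacian of this graph plus the diagonal matrix with entries $\hat w_u/N$. It has $O(m)$ nonzero entries, and all weights lie between $1/N^2$ and $O(M)$.

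The remaining part of~\eqref{eq:norm} is the restriction of the form $\mathbf S$ to the subspace $\mathcal V=\bigoplus_{u,\theta}V_\theta$ of $\bigoplus_{u,\theta}\RR^{A_u/\theta}$. Split $\mathbf S$ into blocks indexed by pairs $(u,\theta)$. Each diagonal block is a multiple of the identity. Each other block is a multiple of an identification from Corollary~\ref{cor:coordinates}(b). Hence $\mathcal V$ is invariant under $\mathbf S$, and the orthogonal projection onto $\mathcal V$ commutes with $\mathbf S$.

For a right-hand side in $\mathcal V$, the restricted system thus has the same solution as the full one. We solve the full system by Theorem~\ref{th:laplace} and project the answer onto $\mathcal V$. The projection does not increase the error in the norm defined by $\mathbf S$. \qed

\subsection{Proof of Theorem~\ref{th:solve}: solving the relaxation}

It suffices to reach excess $O(\varepsilon)$ for $\varepsilon\in(0,1)$. The hidden constants below do not depend on $\varepsilon$. Consider the convex function
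\[
Q(x)=\cost(x)+\frac M\varepsilon\pen(x)+\frac{\varepsilon N}M\|x\|_\calX^2 .
\]
By Lemma~\ref{lemma:norm}(a) it is $L$-smooth for some $L=\Theta(M/\varepsilon)$. By Lemma~\ref{lemma:norm}(b), $Q(x^z)\le\OPT+O(\varepsilon)$. Lemma~\ref{lemma:norm}(c) and the inequality $C\sqrt{Mp}\le\frac{Mp}{2\varepsilon}+\frac{C^2\varepsilon}2$ give
\begin{equation}\label{eq:coercive}
Q(x)\ge\OPT-O(\varepsilon)+\frac M{2\varepsilon}\pen(x)+\frac{\varepsilon N}M\|x\|_\calX^2 .
\end{equation}
So $Q$ has a minimizer $x^*$, and $\|x^*\|_\calX^2=O(M/N)$.

\myparagraph{Minimizing $Q$}
Apply Theorem~\ref{th:agd} with $K=\lceil M/(\varepsilon\sqrt N)\rceil$ steps and gradient error $e=L/(K+1)^2$. The last iterate $x$ has $Q(x)\le\OPT+O(\varepsilon)$. By the definition of $Q$ and by~\eqref{eq:coercive},
\begin{equation}\label{eq:output}
\cost(x)\le\OPT+O(\varepsilon),\qquad\pen(x)=O(\varepsilon^2/M).
\end{equation}
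Let us check that this gradient error can be achieved. If it was achieved at all earlier steps, then Theorem~\ref{th:agd} and~\eqref{eq:coercive} bound the norms of the earlier iterates by a fixed polynomial in $M/\varepsilon$. The next gradient is taken at a linear combination of the last two iterates with bounded coefficients. By smoothness its norm is also polynomially bounded. An inverse polynomial relative error is therefore enough, and by Lemma~\ref{lemma:norm}(d) each step takes time $m^{1+o(1)}\log^{O(1)}(M/\varepsilon)$.

\myparagraph{Restoring feasibility}
The point $x$ may still have a lot of negative mass inside the algebras. We cover it by adding a multiple of $\tilde\lambda$. Let $(\bar x,\bar\nu)$ be given by~\eqref{eq:average}, and let $\tilde\nu$ be the marginals of $\tilde\lambda$. Put $b=\varepsilon N/M$ and
\[
(x',\nu')=\frac{(\bar x,\bar\nu)+b\Lambda\,(\tilde\lambda,\tilde\nu)}{1+b\Lambda}.
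\]
This is a signed solution. Since $b\Lambda\ex(\tilde\lambda)=O(\varepsilon)$, we have $\cost(x')\le\OPT+O(\varepsilon)$. By Lemma~\ref{lemma:sampling}(c),
\[
\bar x_t(s)+b\Lambda\tilde\lambda_t(s)\ge\sum_Rp_t(R)\big(x_{(t,R)}(s)+b\cdot\mathbf 1[s\in R]\big).
\]
Every real $a$ satisfies $(a+b)^-\le(a^-)^2/(4b)$. Using this for the entries inside the algebras, and~\eqref{eq:mismatch} for everything else, we obtain
\[
\err(x',\nu')\le O\big(\sqrt{M\pen(x)}\big)+\frac{N\pen(x)}{4b}=O(\varepsilon)
\]
by~\eqref{eq:output}. Lemma~\ref{lemma:repair}(a) now gives a point of $\calP$ with excess $O(\varepsilon)$. \qed

\section{Rounding: proof of Theorem~\ref{th:rounding}}\label{sec:rounding}

Let $q=|D|$ and $\eta\in(0,1/2)$. A \emph{round} with a commutative operation $g$ transforms a distribution on $D^r$ as follows. Draw two independent samples and apply $g$ to them. Then, independently for each coordinate and with probability $\eta$, replace that coordinate by a uniformly random label. We need the following version of the correlation decay theorem of~\cite{BCR}, in which noise is added at every round.

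\begin{lemma}\label{lemma:decay}
There is $J=O(\log^2(1/\eta))$ with the following property. For any initial distribution and any $J$ commutative operations, the distribution after $J$ rounds is within $\ell_1$-distance $O(\eta)$ of the product of its marginals.
\end{lemma}
\begin{proof}
Fix a coordinate. Let $X_j$ be this coordinate after $j$ rounds and $Y_j$ the tuple of the other coordinates. Define
\[
\sigma_j=\max\big\{\EE\big[\EE[\phi(X_j)\mid Y_j]^2\big]\;:\;\EE\phi(X_j)=0,\ \EE\phi(X_j)^2\le1\big\}.
\]
Given $Y_1$ and the value of the coordinate before the noise, $X_1$ takes each label with probability at least $\eta/q$. So the conditional variance of $\phi(X_1)$ is at least $(\eta/q)\operatorname{Var}\phi(X_1)$. It follows that $\sigma_1\le1-\eta/q$.

Let $n=2^\ell$ be the least power of two with $n\ge64q^3/\eta$, and let $c=1/(128q^2)$. We claim that
\begin{equation}\label{eq:recursion}
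\sigma_{j+\ell}\le\sigma_j\big(1-c(1-\sigma_j)\big)\qquad\forall j\ge1 .
\end{equation}
The pair $(X_{j+\ell},Y_{j+\ell})$ is computed by a complete binary tree from $n$ independent copies $(X^l,Y^l)$ of $(X_j,Y_j)$. The $X$-side and the $Y$-side use independent noise. Let $Z=\phi(X_{j+\ell})$ have mean $0$ and variance $1$, and put $F=\EE[Z\mid X^1,\ldots,X^n]$.

Since the operations are commutative, the function $h(a)=\EE[Z\mid X^l=a]$ is the same for all leaves $l$. The part of degree one in the Efron--Stein decomposition of $F$ is thus $S=\sum_lh(X^l)$. Put $W=\EE S^2$. As $S$ is an orthogonal projection of $Z$, we have $\EE(Z-S)^2=1-W$. Conditioning on $Y^1,\ldots,Y^n$ keeps the Efron--Stein components orthogonal, and multiplies the squared norm of a component of degree $d$ by at most $\sigma_j^d$. Therefore
\[
\EE\big[\EE[Z\mid Y_{j+\ell}]^2\big]\le\EE\big[\EE[F\mid Y^1,\ldots,Y^n]^2\big]\le W\sigma_j+(1-W)\sigma_j^2 .
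\]
For~\eqref{eq:recursion} it remains to show that $1-W\ge c$. We may assume that $W\ge1/2$.

Each label has probability at least $\eta/q$ under $X_j$, so $|h|\le\sqrt{q/\eta}\,(\EE h^2)^{1/2}$. By the Berry--Esseen theorem, the distribution function of $S$ is within $\sqrt{q/(\eta n)}\le1/(8q)$ of that of a centered Gaussian with variance $W$. Hence $S$ falls in any given interval of length $1/(4q)$ with probability at most $1/(2q)$. The variable $Z$ takes at most $q$ values, so $|Z-S|\ge1/(8q)$ with probability at least $1/2$. This gives $1-W\ge c$ and proves~\eqref{eq:recursion}.

By~\eqref{eq:recursion}, every $\ell$ rounds multiply the ratio $\sigma/(1-\sigma)$ by at most $1-c/(1+c\sigma)\le1-c/2$. This ratio starts below $q/\eta$, and $\ell=O(\log(1/\eta))$. So $\sigma_J\le\eta^2$ for some $J=O(\log^2(1/\eta))$ that depends only on $q$ and $\eta$. Then
\[
\big|\Pr[X_J=a,\,Y_J=a']-\Pr[X_J=a]\Pr[Y_J=a']\big|\le\eta\qquad\forall a,a' .
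\]
Thus each coordinate is $O(\eta)$-close to being independent of all the others, and hence of any subset of them. Splitting off the coordinates one at a time proves the lemma.
\end{proof}

We now prove Theorem~\ref{th:rounding}. Starting from $\lambda'$, we perform $J$ rounds. In each round the same operation $g\in\supp(\omega)$ is used for all terms, so the point stays in $\calP$. We choose the $g$ that gives the smallest cost before the noise is added. By~\eqref{eq:fpol}, this cost is at most the current one, and the noise adds $O(\eta M)$. A round takes time $O(m)$.

After the last round, label the variables independently according to their marginals. The variables of each term are distinct, so by Lemma~\ref{lemma:decay} the expected cost is at most
\[
\cost(\lambda')+O(\eta MJ)=\cost(\lambda')+O(\sqrt\eta\,M).
\]
Take $\eta=(\varepsilon/(CM))^2$ for a large constant $C$. The expected cost is then at most $\cost(\lambda')+\varepsilon$. The method of conditional expectations finds a labeling of at most this cost in time $O(m)$. \qed

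\section{Open questions}\label{sec:open}

The main question left open concerns the true exponent.
\begin{itemize}
\item Can $\delta$ be chosen independently of the language? Is every tractable finite-valued language solvable in time $m^{1+o(1)}$? Our loss comes from the factor $N^k$ in Lemma~\ref{lemma:sampling}(c): a tuple generated by $k$ rare tuples can be much rarer than each of them.
\item Can the factor $M^{1-\delta}$ be replaced by $m^{1-\delta}\log^{O(1)}M$? A scaling algorithm would seem to need a proximity theorem for the dual of BLP.
\end{itemize}
There are also questions about the reach of the method.
\begin{itemize}
\item Does Theorem~\ref{th:decomposition} hold for every finite algebra with a Taylor operation?
\item Is there an analogue of Theorem~\ref{th:main} for languages with infinite values that are solved by BLP? The bound on the multipliers in Lemma~\ref{lemma:repair}(b) uses finiteness.
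\end{itemize}

\end{document}
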